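\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}

\newtheorem*{bigtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\Pa}{\mathcal P}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\St}{\operatorname{St}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title{\bf On the finite simple images of\\ finitely presented amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an integer $Q$, we construct a finitely presented amenable group that maps onto every finite simple group of Lie type over $\mathbb F_q$ with $q\le Q$. The group is an extension of a locally finite group by a free abelian group. It is built from Steinberg groups over locally finite rings that need only finitely many generators and relations up to the action of a free abelian group of automorphisms.
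\end{abstract}

\section{Introduction}

Which finite simple groups can be images of a single finitely presented group $\Gamma$? And if $\Gamma$ has many such images, what does this force on $\Gamma$ itself? The first question has been studied for many groups of geometric origin. Everitt \cite{Ev} proved that an oriented Fuchsian group maps onto almost all alternating groups, and Liebeck and Shalev \cite{LS} that one of genus at least 2 maps onto almost all finite simple groups. King \cite{Ki} settled a conjecture of Tamburini and Wilson by showing that a free product of two nontrivial finite groups, other than $C_2\ast C_2$, maps onto all finite simple groups of large rank. Among rigid groups, Ershov, Jaikin-Zapirain and Kassabov \cite{EJK} found a group with property (T) that maps onto all simple groups of Lie type of rank at least 2. In unbounded rank the general question is undecidable \cite{BELS}.

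All the groups just named contain non-abelian free subgroups, and in bounded rank there is a reason for this. If a finitely generated group has infinitely many simple images of one Lie type and rank, then an ultraproduct of their adjoint representations has an image that is not virtually soluble, and the Tits alternative \cite{Ti} supplies a free subgroup.

In unbounded rank there are finitely generated amenable examples. B.~H.~Neumann \cite{Ne} found them for alternating groups, and Lubotzky and Weiss \cite{LW} for the groups $SL_n(p)$ with $p$ fixed. These examples are (locally finite)-by-cyclic, and they are far from being finitely presented: by a theorem of Bieri and Strebel \cite{BS1}, every finitely presented group that maps onto one of them has a non-abelian free subgroup. Finitely presented amenable groups need not be close to soluble, as is shown by an example of Grigorchuk \cite{Gr} and by the recent construction of an infinite simple one \cite{OA}. However, we know of no earlier example of a finitely presented group without non-abelian free subgroups that has infinitely many non-abelian finite simple images.

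In this paper we show that such groups exist, and that over a fixed field they can have every group of Lie type as an image.

\begin{bigtheorem}
Let $Q$ be a positive integer. There is a finitely presented amenable group $\Gamma$ that maps onto every finite simple group of Lie type over $\mathbb F_q$, for every $q\le Q$. Moreover, $\Gamma$ has a locally finite normal subgroup with free abelian quotient.
\end{bigtheorem}

Thus all these simple groups have generating sets of a fixed size that satisfy one finite list of relations, and the relations by themselves force amenability. The bound on $q$ cannot be dropped, even if small ranks are excluded, because of the Tits alternative. Our method does not reach the alternating groups, and we do not know whether $\Gamma$ can be taken residually finite.

The group $\Gamma$ is assembled from groups $\St(\A)\rtimes T$. Here $\A$ is a locally finite ring, $\St(\A)$ is a Steinberg group over it, and $T$ is a free abelian group acting on $\A$. The main difficulty is to force $\A$ to be locally finite with finitely many $T$-orbits of relations, while keeping simple modules of unbounded dimension. In our ring, local finiteness comes down to the identities
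\[
\beta(u)\beta(u')=\beta(u')\beta(u),\qquad \beta(u)^q=\beta(u)
\]
for an infinite family of elements $\beta(u)$ on which the action of $T$ is of no help. We derive all of these identities from finitely many relations, modelled on the natural maps between the tensor powers of a vector space.

Several tools are borrowed. Tame modules are due to Bieri and Strebel \cite{BS2}, following an example of Baumslag \cite{Ba}, and testing tameness by valuations is standard \cite{BG}. The use of a chain of independent tori to avoid opposite weights goes back to Abels \cite{Ab}. Our Steinberg generators are indexed by vectors, in the spirit of van der Kallen \cite{vdK}. The induction in Section 4 adapts that of Krsti\'c and McCool \cite{KM} for finitely presented rings, and Section 5 uses the rank reduction of Tavgen' \cite{Ta}.

The paper is organized as follows. Section 2 contains notation and preliminary results. In Section 3 we state Theorem \ref{groups}, on Steinberg groups, and Theorem \ref{rings}, on the existence of a suitable ring, and deduce the main theorem from them. Sections 4 and 5 prove the first of these, and Sections 6 and 7 the second.

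\section{Notation and preliminary results}

\subsection{Notation}

Throughout, $k=\mathbb F_q$, and $T$ denotes a free abelian group of finite rank. We write $[x,y]=xyx^{-1}y^{-1}$.

\begin{lemma}\label{comm}
Let $A,B,C$ be elements of a group. Suppose that $[A,C]=1$, and that $[B,C]$ commutes with $C$ and with $[A,B]$. Then $[[A,B],C]=[A,[B,C]]$.
\end{lemma}

\begin{proof}
We have $A[B,C]A^{-1}=[[A,B]B,C]=[B,C]\,[[A,B],C]$, and the last two factors commute.
\end{proof}

A ring, possibly without identity, is \emph{locally finite} if each finite subset generates a finite subring. Nilpotent $k$-algebras are locally finite. Locally finite $k$-algebras are closed under forming matrix algebras and under extensions \cite[\S6.4]{He}.

\subsection{Tame modules and tame rings}

Let $M$ be a $\Z T$-module. Call a homomorphism $\chi:T\to\mathbb R$ a \emph{character}. It is \emph{good} for $M$ if some element of $\Z T$ supported on $\{\tau:\chi(\tau)>0\}$ acts on $M$ as the identity. Let $\Delta(M)$ consist of $0$ and the characters that are not good. The module $M$ is \emph{tame} if it is finitely generated and $\Delta(M)\cap-\Delta(M)=\{0\}$.

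Each character in $\Delta(M)$ vanishes on the elements of $T$ that act trivially. A quotient of a tame module is tame. Also $\Delta(M_1\oplus M_2)=\Delta(M_1)\cup\Delta(M_2)$, since $\zeta_1+\zeta_2-\zeta_1\zeta_2$ acts as the identity on the sum if $\zeta_i$ does so on $M_i$. The following is contained in \cite[Theorem A and Proposition 2.1]{BS2}.

\begin{theorem}[\cite{BS2}]\label{BS}
If $M$ is tame, then $M\rtimes T$ is finitely presented.
\end{theorem}

The next fact is also well known.

\begin{lemma}\label{square}
If $M$ is tame, then $M\otimes_\Z M$ is finitely generated under the diagonal action of $T$.
\end{lemma}

\begin{proof}
The module is generated by the elements $a\otimes\tau b$, with $\tau\in T$ and $a,b$ in a finite generating set of $M$. Regard $T$ as a lattice in a Euclidean space. By compactness there are $\eta>0$ and finitely many $\zeta\in\Z T$ acting as the identity, such that for each unit vector $\xi$ one of them is supported on $\{\sigma:\xi\cdot\sigma\le-\eta\}$ or on $\{\sigma:\xi\cdot\sigma\ge\eta\}$. Apply this to the direction of $\tau$, and replace $b$ by $\zeta b$ in the first case and $a$ by $\zeta a$ in the second. If $|\tau|$ is large, this expresses $a\otimes\tau b$ by $T$-translates of elements $a\otimes\tau'b$ with $|\tau'|<|\tau|$.
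\end{proof}

Let $\A$ be a ring with identity and with an involution $*$ (an anti-automorphism of order at most 2). Let $T$ act on $\A$ by automorphisms commuting with $*$. For a $\Z T$-submodule $M=M^*$ containing $1$, let $\F(M)$ be the quotient of the tensor ring $\bigoplus_{r\ge1}M^{\otimes r}$ by the relations $1\otimes a=a=a\otimes1$, for $a\in M$. It inherits an involution and an action of $T$. We call $\A$ a \emph{tame $T$-ring}, with \emph{generating module} $M$, if $M$ is tame, the map $\F(M)\to\A$ is onto, and its kernel is generated as an ideal by finitely many $T$-orbits.

\subsection{Classical groups}

We treat the four families together, using a ring $\K$ with involution and a sign $\lambda$.
\begin{center}
\begin{tabular}{llll}
Case & $\K$ & Involution & $\lambda$\\ \hline
linear & $k\times k$ & exchange of factors & $1$\\
unitary & $\mathbb F_{q^2}$ & $q$th power & $1$\\
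symplectic & $k$ & trivial & $-1$\\
orthogonal & $k$ & trivial & $1$
\end{tabular}
\end{center}
A \emph{classical space} is a free $\K$-module $X$ of finite rank with a non-degenerate $\lambda$-hermitian form, linear in the second variable. The form is alternating in the symplectic case, and is the polar form of a given quadratic form in the orthogonal case. We write $\dim X$ for the rank, and $\Omega(X)$ for the corresponding group $SL$, $SU$, $Sp$ or $\Omega$. When $\dim X\ge8$, this group is quasisimple, and the quotient of the isometry group by it has exponent dividing $2(q^2-1)$.

For singular vectors $y,y'$ with $(y,y')=0$, the Siegel transformation
\[
t_{y,y'}:\ \xi\longmapsto \xi+y\,(y',\xi)-\lambda\, y'\,(y,\xi)
\]
lies in $\Omega(X)$.

\begin{lemma}\label{siegel}
Let $X=W\perp X'$ with $\dim W\ge8$, and let $\Sigma$ be a set of singular vectors that generates $X'$ additively. Then $\Omega(X)$ is generated by the Siegel transformations $t_{y,y'}$ with $y\in W$ and $y'\in W\cup\Sigma$.
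\end{lemma}

\begin{proof}
Those with $y'\in W$ generate a non-central normal subgroup of $\Omega(W)$, hence all of it. Let $y,y^-$ be a hyperbolic pair in $W$, and let $R_y$ be the unipotent radical of the stabilizer of $\K y$. The natural map $R_y\to y^\perp/\K y$ has its kernel in $\Omega(W)$, and its image is generated by the images of $R_y\cap\Omega(W)$ and of the $t_{y,y'}$ with $y'\in\Sigma$. So the group in question contains $R_y$, and likewise $R_{y^-}$. The unipotent radicals of two opposite parabolic subgroups generate $\Omega(X)$.
\end{proof}

\subsection{Steinberg groups}

Let $\A$ be a ring with involution, and let $\lambda=\pm1$. An \emph{index system} is a finite set $\I$ with a function $\gamma:\I\times\I\to\A$ such that
\[
\gamma(u,u)=0,\qquad\gamma(v,u)=\lambda\gamma(u,v)^*.
\]
We say that $u,v$ are \emph{orthogonal}, written $u\perp v$, if $\gamma(u,v)=0$. We require $\I$ to contain five disjoint pairs $\{e_i,f_i\}$, $1\le i\le5$, such that $\gamma(f_i,e_i)=1$ and both $e_i$ and $f_i$ are orthogonal to every index outside their pair. We call $i$ \emph{spare} for a list of indices if neither $e_i$ nor $f_i$ is in the list.

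The group $\St(\A)$ has generators $x_{uv}(a)$, for $u\perp v$ and $a\in\A$, where $u=v$ is allowed. Its relations are
\begin{align}
x_{uv}(a+b)&=x_{uv}(a)\,x_{uv}(b),\tag{S1}\\
x_{uv}(a)&=x_{vu}(-\lambda a^*),\tag{S2}\\
[x_{uv}(a),x_{v'w}(b)]&=x_{uw}\big(a\,\gamma(v,v')\,b\big),\tag{S3}
\end{align}
where (S3) is imposed whenever $u$ and $w$ are orthogonal to each other and to $v,v'$. In particular, two generators commute if their four indices are mutually orthogonal.

\section{Main results and reduction of the proof}

The first result is proved in Sections 4 and 5.

\begin{theorem}\label{groups}
Let $\A$ be a locally finite tame $T$-ring with generating module $M$. Take an index system such that the values of $\gamma$ are $T$-fixed elements of $M$. Then $\St(\A)\rtimes T$ is finitely presented, and $\St(\A)$ is locally finite.
\end{theorem}

The second is proved in Sections 6 and 7.

\begin{theorem}\label{rings}
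Let $\K$ be as in \S2.3. For some $T$ there is a locally finite tame $T$-ring $\A$, which is a $\K$-algebra and whose generating module $M$ is a $\K$-submodule, and there are $T$-fixed idempotents $\pi=\pi^*$ and $\epsilon$ in $M$, with the following properties. The group $T$ acts $\K$-linearly, and $*$ extends the involution of $\K$. For every sufficiently large integer $r$ there are
\begin{itemize}
\item a free $\K$-module $E$ with a non-degenerate hermitian form $\langle\ ,\ \rangle$, on which $T$ acts by isometries, and
\item a surjective $T$-equivariant homomorphism of $\K$-algebras $\A\to\End_\K(E)$ that takes $*$ to the adjoint,
\end{itemize}
such that $\pi E$ is spanned by a vector $z$ with $\langle z,z\rangle=1$, the module $\epsilon E$ is free, and
\[
5\dim E+\dim\epsilon E=r.
\]
\end{theorem}

\begin{proof}[Proof of the main theorem]
Fix $q$, one of the four cases of \S2.3, and a classical space $W$ of dimension 8 or 9. Take $\A,T,M,\pi,\epsilon$ from Theorem \ref{rings}. Let
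\[
\widetilde W=W\perp H_0\perp H_1\perp\dots\perp H_5,
\]
where $H_i$ has a basis of singular vectors $e_i,f_i$ with $(f_i,e_i)=1$. Let $\I$ consist of these twelve vectors and the singular vectors of $W$. Put $\epsilon_u=\pi$ for $u\in W$, put $\epsilon_{e_0}=\epsilon$ and $\epsilon_{f_0}=\epsilon^*$, and put $\epsilon_u=1$ for the remaining ten indices. Then
\[
\gamma(u,v)=(u,v)\,\epsilon_u^*\epsilon_v
\]
defines an index system to which Theorem \ref{groups} applies. Let $T'$ be the group of $2(q^2-1)$th powers in $T$, and set
\[
\Gamma_W=\St(\A)\rtimes T'.
\]
This group is (locally finite)-by-(free abelian), and it is finitely presented because it has finite index in $\St(\A)\rtimes T$.

Let $r$ be large, and let $E$ be as in Theorem \ref{rings}. Give $\widetilde W\otimes_\K E$ the product form. In the orthogonal case, use the tensor product of a quadratic form and a symmetric bilinear form. Consider the submodule
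\[
X=\sum_{u\in\I}u\otimes\epsilon_uE .
\]
We have $W\otimes\pi E\cong W$, and $\epsilon^*E$ is dual to $\epsilon E$. Hence $X$ is the orthogonal sum of $W$ and $r$ hyperbolic planes. The group $T$ acts on it by isometries, through $E$.

For $u\in\I$, write $u$ also for the map $E\to X$, $y\mapsto u\otimes\epsilon_uy$, and define $u^\dagger:X\to E$ by $\langle y,u^\dagger\xi\rangle=(uy,\xi)$. Then $u^\dagger v=\gamma(u,v)$ on $E$. For $u\perp v$ and $a\in\A$ put
\[
n_{uv}(a)=u\,a\,v^\dagger-\lambda\,v\,a^*u^\dagger\in\End_\K(X).
\]
The maps $1+n_{uv}(a)$ clearly satisfy (S1) and (S2). In the situation of (S3), let $n=n_{uv}(a)$ and $n'=n_{v'w}(b)$. Then $n^2=n'^2=nn'n=n'nn'=0$ and $nn'-n'n=n_{uw}(a\gamma(v,v')b)$, so (S3) holds too. We obtain an action of $\St(\A)\rtimes T$ on $X$.

If $a$ acts on $E$ as $y\mapsto y_1\langle y_2,y\rangle$, then $1+n_{uv}(a)=t_{uy_1,vy_2}$. Operators of this form generate $\End_\K(E)$ additively, and all of them come from $\A$. So the image of $\St(\A)$ is $\Omega(X)$, by Lemma \ref{siegel}. The image of $T'$ lies in $\Omega(X)$ as well. Therefore $\Gamma_W$ maps onto $\Omega(X)$.

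Every classical space of large dimension is the orthogonal sum of hyperbolic planes and a space of dimension 8 or 9. For $q\le Q$ there are finitely many choices of $W$, and the groups $\Gamma_W$ between them map onto all but finitely many of the simple groups in the theorem. Let $\Gamma$ be the direct product of these groups $\Gamma_W$ and the remaining simple groups. It is finitely presented and (locally finite)-by-(free abelian), hence amenable.
\end{proof}

\section{Steinberg groups: finite presentation}

In this section we prove the first assertion of Theorem \ref{groups}. Write $\F=\F(M)$. Let $G$ be the group with generators $x_{uv}(a)$, for $u\perp v$ and $a\in M$, subject to (S1), (S2) and the following instances of (S3), all with $a,b\in M$:
\begin{enumerate}
\item[(i)] those with $v\perp v'$;
\item[(ii)] those with $(v,v')=(f_i,e_i)$, $1\le i\le 5$, in which $a=1$ or $b=1$;
\item[(iii)] those with $a=b=1$.
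\end{enumerate}

\begin{lemma}\label{Gfp}
The group $G\rtimes T$ is finitely presented.
\end{lemma}

\begin{proof}
The modules $M$ and $M\oplus M$ are tame. By Theorem \ref{BS}, finitely many generators and relations account for the action of $T$, for (S1) and for (i). Given these, and given the indices, the set of $a\in M$ for which (S2) holds is a $\Z T$-submodule. The same is true for each family of relations (ii), since the right-hand side commutes with both entries of the commutator. So it suffices to impose these relations on module generators. There are finitely many relations (iii).
\end{proof}

\begin{lemma}\label{free}
The natural map $G\to\St(\F)$ is an isomorphism.
\end{lemma}

\begin{proof}
We extend the maps $x_{uv}:M\to G$ to $\F$ and verify (S1)--(S3). This gives the inverse map.

\emph{Step 1.} We define $x_{uv}(\mathbf a)\in G$ for each non-empty finite sequence $\mathbf a$ of elements of $M$, in such a way that
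\begin{enumerate}
\item[(a)] $x_{uv}(\mathbf{ab})=[x_{uf_i}(\mathbf a),x_{e_iv}(\mathbf b)]$ whenever $i$ is spare for $u,v$;
\item[(b)] $x_{uv}(\mathbf a)$ commutes with $x_{u'v'}(\mathbf b)$ if $u,v,u',v'$ are mutually orthogonal.
\end{enumerate}
Suppose this has been done for all sequences of length at most $r$. Let $\mathbf{abc}$ have length $r+1$, with all three parts non-empty, and let $i\ne j$ be spare for $u,v$. By (a) and (b), Lemma \ref{comm} applies to $x_{uf_i}(\mathbf a)$, $x_{e_if_j}(\mathbf b)$, $x_{e_jv}(\mathbf c)$, and it gives
\[
[x_{uf_j}(\mathbf{ab}),x_{e_jv}(\mathbf c)]=[x_{uf_i}(\mathbf a),x_{e_iv}(\mathbf{bc})].
\]
When $r=1$ the same equation holds with $\mathbf b$ empty, by taking $x_{e_if_j}(1)$ as the middle element and using (ii). At least three values of $i$ are spare for $u,v$. It follows that, for a sequence of length $r+1$, the commutator in (a) depends neither on $i$ nor on where the sequence is cut. We take it as the definition.

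To check (b), choose $i$ spare for $u,v,u',v'$ and write $x_{uv}(\mathbf a)$ as a commutator by (a). If $\mathbf b$ has length at most $r$, both entries commute with $x_{u'v'}(\mathbf b)$. A second application of this argument covers length $r+1$.

\emph{Step 2.} By (a), (b) and induction, $x_{uv}(\mathbf a)$ is additive in each term of $\mathbf a$. So $x_{uv}$ extends to an additive map on the tensor ring of $M$, still satisfying (a) and (b). By (a), the common kernel of all the $x_{uv}$ is an ideal. By (ii), it contains $1\otimes a-a$ and $a\otimes1-a$. Thus $x_{uv}$ is defined on $\F$, and (S1) holds.

\emph{Step 3.} Let $u,v,v',w$ be as in (S3), let $\{e,f\}$ be a spare pair for them, and put $\gamma=\gamma(v,v')$. Apply Lemma \ref{comm} to $x_{uf}(a)$, $x_{ev}(1)$, $x_{v'w}(1)$. Using (iii), we get
\[
[x_{uv}(a),x_{v'w}(1)]=[x_{uf}(a),x_{ew}(\gamma)]=x_{uw}(a\gamma).
\]
This is (S3) for $b=1$. Now apply the lemma to $x_{uv}(a)$, $x_{v'f}(1)$, $x_{ew}(b)$, to get
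\[
[x_{uv}(a),x_{v'w}(b)]=[x_{uf}(a\gamma),x_{ew}(b)]=x_{uw}(a\gamma b).
\]
Finally, if (S2) holds for $a$ and $b$ with all indices, then since $\gamma(e,f)=\lambda$,
\[
x_{uv}(ab)=[x_{fu}(-\lambda a^*),x_{ve}(-\lambda b^*)]=x_{vu}(\lambda b^*a^*)^{-1}=x_{vu}(-\lambda(ab)^*).
\]
So (S2) holds on $\F$.
\end{proof}

Let $\rho_1,\dots,\rho_m$ represent $T$-orbits that generate the kernel of $\F\to\A$. Add to $G\rtimes T$ the finitely many relations $x_{uv}(\rho_l)=1$. In the quotient, the set of $a\in\F$ with $x_{uv}(a)=1$ for all $u\perp v$ is a $T$-invariant ideal, by (a). Hence the quotient is $\St(\A)\rtimes T$, and this group is finitely presented by Lemmas \ref{Gfp} and \ref{free}.

\section{Steinberg groups: local finiteness}

If $\A$ is locally finite, then each finite subset of $\St(\A)$ lies in the image of $\St(\A_0)$, for some finite subring $\A_0=\A_0^*$ containing the values of $\gamma$. The following result therefore completes the proof of Theorem \ref{groups}.

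\begin{proposition}
If $\A$ is finite, then so is $\St(\A)$.
\end{proposition}

\begin{proof}
Write $G=\St(\A)$, let $Z$ be its centre, and put $X_{uv}=X_{vu}=x_{uv}(\A)$. For $u\in\I$ let $Q_u=\langle X_{uv}:v\perp u\rangle$. By (S3), $X_{uu}$ is central in $Q_u$ with abelian quotient, so $Q_u$ is finite.

Let $\I'=\I\setminus\{e_1,f_1,e_2,f_2\}$, and for $u\notin\I'$ let $P_u=\langle X_{uv}:v\in\I'\rangle$. Define
\begin{align*}
N_1^+&=Q_{e_1}, & N_1^-&=Q_{f_1}, & L_1^+&=P_{e_2}, & L_1^-&=P_{f_2},\\
N_2^+&=\langle P_{e_1},P_{e_2}\rangle, & N_2^-&=\langle P_{f_1},P_{f_2}\rangle, & L_2^+&=X_{e_1f_2}, & L_2^-&=X_{f_1e_2},
\end{align*}
and put $G_i=\langle L_i^+,L_i^-\rangle$. Suppose that $u$ lies in one of the first two pairs, that $\{w,w'\}$ is the other, and that $v,v'\in\I'$. Then (S3) gives
\begin{equation}\label{B2}
[X_{uv},X_{v'w}]\le X_{uw},\qquad [X_{uw'},X_{wv}]=X_{uv},\qquad [X_{uw},X_{wv}]=[X_{uu},X_{wv}]=1 .
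\end{equation}
Hence $G_i$ normalizes $N_i^+$ and $N_i^-$. Commutators through the third pair show that $X_{uu}\le P_u$ and $X_{uw}\le\langle P_u,P_w\rangle$. Consequently
\[
U^+:=N_1^+L_1^+=N_2^+L_2^+\qquad\text{and}\qquad U^-:=N_1^-L_1^-=N_2^-L_2^-
\]
are finite subgroups. Commutators through the first pair show that $X_{vv'}\le\langle P_{e_1},P_{f_1}\rangle$ when $v\perp v'$. So the four groups $P_u$ generate $G$, and by the second formula in \eqref{B2},
\[
G=\langle N_1^+,N_1^-\rangle=\langle N_2^+,N_2^-\rangle=\langle G_1,G_2\rangle .
\]

The elements of $G_i$ that centralize the finite groups $N_i^\pm$ form a subgroup of finite index in $G_i$, and they lie in $Z$. So there is an integer $c$ with $G_iZ=(L_i^+L_i^-)^cZ$ for $i=1,2$. Then
\[
(U^+U^-)^cZ=(L_i^+L_i^-)^c(N_i^+N_i^-)^cZ=G_i\,(N_i^+N_i^-)^cZ .
\]
This set is invariant under left multiplication by $G_1$ and by $G_2$, so it equals $G$. Thus $Z$ has finite index, and $[G,G]$ is finite by Schur's theorem. Since $G$ is perfect by (S3), it is finite.
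\end{proof}

\section{The ring: an algebra of paths}

In this section we construct a finitely presented $k$-algebra $\C$ with a locally finite ideal $\C_+$, and a family of simple modules for it. The ring $\A$ will be a ring of matrices over $\C$. The definitions are modelled on the modules of \S6.3.

\subsection{Vertices}

Choose distinct monic irreducible polynomials $g_1,\dots,g_{2q}\in k[t]$, including all $q$ of degree one. Let
\[
R=k[t,g_1^{-1},\dots,g_{2q}^{-1}],\qquad U_0=\langle g_1,\dots,g_{2q}\rangle\le R^\times,\qquad L=R^{q+2},\qquad U=U_0^{q+2},
\]
where the last two are direct products. Let $p_0,\dots,p_{q+1}$ be the primitive idempotents of $L$. Since $t,t-1\in U_0$, the $k$-span of $U$ contains each $p_i$, and so equals $L$. Tensor products in this section are over $k$ unless indicated.

We attach to each of finitely many \emph{vertices} $x$ a free abelian group $T_x$, and a commutative $k$-algebra $S_x$ spanned by a homomorphic image of $T_x$.
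\begin{itemize}
\item There are vertices $0,1,\dots,q$, with $T_j=U^j$ and $S_j=L^{\otimes j}$. In particular $S_0=k$.
\item There are two vertices $c=c_1,c_2$. Each comes with two of the previous vertices $j,j'$, and with homomorphisms $\theta:T_c\to T_j$ and $\theta':T_c\to T_{j'}$, as follows:
\[
\begin{array}{lllll}
c_1: & T_c=U^2, & (j,j')=(2,2), & \theta(u,u')=(u,u'), & \theta'(u,u')=(u',u);\\
c_2: & T_c=U, & (j,j')=(q,1), & \theta(u)=(u,\dots,u), & \theta'(u)=u.
\end{array}
\]
We let $S_c$ be the span of the image of $T_c$ in $S_j\times S_{j'}$.
\item There are two further vertices $c_1^*,c_2^*$, where $T_{c^*}$ and $S_{c^*}$ are copies of $T_c$ and $S_c$.
\end{itemize}
Put $\Theta=\prod_xT_x$ and $S=\prod_xS_x$, and write $j^*=j$ and $c^{**}=c$. Define an involution $*$ on $\Theta$ and on $S$ by reversing the order of the factors at each vertex $j$, and exchanging $c$ with $c^*$.

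\begin{lemma}\label{vertex}
Each $S_x$ is a tame $\Z T_x$-module.
\end{lemma}

\begin{proof}
Finite generation is clear. The group $T_x$ is a direct power of $U_0$. Call a character of $T_x$ \emph{basic} if it is a coordinate projection $T_x\to U_0$ followed by one of $\operatorname{ord}_{g_1},\dots,\operatorname{ord}_{g_{2q}},-\deg$. Any $2q$ distinct basic characters are linearly independent.

Let $0\ne\chi\in\Delta(S_x)$. We claim that there are at most $q$ basic characters such that $\chi(\tau)\ge0$ whenever all of them are non-negative at $\tau$.

The algebra $S_x$ lies in an algebra $\widetilde S$ of the form $S_j$ or $S_j\times S_{j'}$. This is a direct product of algebras $R^{\otimes l}$ with $l\le q$, and $T_x$ acts on each tensor factor through a coordinate projection. Let $S_\chi$ be the subring generated by the images of those $\tau$ with $\chi(\tau)\ge0$. Since $\chi$ is not good, those with $\chi(\tau)>0$ generate a proper ideal of $S_\chi$. Choose a maximal ideal $\mathfrak m$ containing it, and a minimal prime $\mathfrak p\subseteq\mathfrak m$. Being minimal, $\mathfrak p$ is the contraction of a prime of $\widetilde S$. So there is a homomorphism $\phi$ from $\widetilde S$ to a field, with kernel $\mathfrak p$ on $S_\chi$. By Chevalley's extension theorem, this field has a Krull valuation $\nu$ that is positive on $\phi(\mathfrak m)$. Then $\chi(\tau)>0$ implies $\nu\phi(\tau)>0$. Taking inverses, we see that $\nu\phi(\tau)\ge0$ implies $\chi(\tau)\ge0$.

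The map $\phi$ factors through one $R^{\otimes l}$, and so is the product of $l\le q$ homomorphisms $\phi_i$ defined on $R$. If $\nu\phi_i(t)<0$, then $\nu\phi_i$ is a positive multiple of $-\deg$ on $U_0$. Otherwise all the values $\nu\phi_i(g_m)$ are non-negative, and at most one is positive because the $g_m$ are coprime. So $\nu\phi$ is a non-negative combination of at most $q$ basic characters, which proves the claim.

If also $-\chi\in\Delta(S_x)$, then $\chi$ vanishes wherever certain basic characters, at most $2q$ in number, are non-negative. These characters are independent, so $\chi=0$, a contradiction.
\end{proof}

\subsection{Arrows and relations}

Introduce arrows
\[
a_j:j-1\to j\quad(1\le j\le q),\qquad o_c:0\to c,\qquad \mu_c:c\to j,\qquad\mu'_c:c\to j',
\]
where $c=c_1,c_2$, and in the last two arrows $j,j'$ are the vertices attached to $c$. For each of these arrows $\alpha:x\to y$, introduce also an arrow $\alpha^*:y^*\to x^*$. Observe that
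\begin{equation}\label{noloop}
x\ne y^*\quad\text{for every arrow }x\to y.
\end{equation}
Let $D$ be the direct sum, over all arrows $\alpha:x\to y$, of the $S$-bimodules $S_y\alpha S_x\cong S_y\otimes S_x$. Let
\[
\Pa=S\oplus D\oplus(D\otimes_SD)\oplus\cdots
\]
be its tensor algebra, and let $\Pa_+$ be the part of positive degree. Products are read from right to left. The involution extends to $\Pa$. Write $e$ for the identity of $S_0$, and put $b_j=a_j^*$, $o_0=e$ and $o_j=a_j\cdots a_1$.

Let $J$ be the ideal generated by the following relations and their images under $*$:
\begin{align}
a_js&=(s\otimes1)\,a_j &&(s\in S_{j-1}),\tag{C1}\\
b_ja_j&=a_{j-1}b_{j-1} &&(2\le j\le q),\tag{C2}\\
\mu_c\tau&=\theta(\tau)\mu_c,\quad \mu'_c\tau=\theta'(\tau)\mu'_c &&(\tau\in T_c),\tag{C3}\\
\mu_co_c&=o_j,\quad \mu'_co_c=o_{j'},\tag{C4}\\
o_j^*\mu_c&=o_{j'}^*\mu'_c.\tag{C5}
\end{align}
It suffices to impose (C1) and (C3) on group generators, so $J$ is finitely generated. Also $J\subseteq\Pa_+$. Put $\C=\Pa/J$ and $\C_+=\Pa_+/J$.

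A \emph{path} is a product of composable arrows and of elements of the groups $T_x$ at the vertices visited. Its length is the number of arrows. Paths span $\C$.

\begin{lemma}\label{corner}
The algebra $e\C e$ is generated by the elements $\beta(u)=b_1ua_1$, for $u\in U$. These commute and satisfy $\beta(u)^q=\beta(u)$. In particular, $e\C e$ is locally finite.
\end{lemma}

\begin{proof}
A path can enter $c$ only by $o_c$, and leave it only by $\mu_c$ or $\mu'_c$. By (C3) and (C4),
\begin{equation}\label{detour}
\mu_c\,\tau\,o_c=\theta(\tau)\,o_j,\qquad \mu'_c\,\tau\,o_c=\theta'(\tau)\,o_{j'} .
\end{equation}
Using these equations and their adjoints, we may rewrite any path from $0$ to $0$ so that it visits only the vertices $0,\dots,q$.

The adjoint of (C1) is $b_j(1\otimes s)=s\,b_j$, and (C2) gives $b_ja_j\cdots a_2=o_{j-1}b_1$. Hence, for $s\in S_{j-1}$ and $u_1,\dots,u_j\in U$,
\begin{align*}
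a_j\,s\,o_{j-1}&=(s\otimes1)\,o_j,\\
b_j\,(u_1\otimes\dots\otimes u_j)\,o_j&=(u_2\otimes\dots\otimes u_j)\,o_{j-1}\,\beta(u_1).
\end{align*}
By induction on the length, each path from $0$ to $j$ within $\{0,\dots,q\}$ equals $\tau o_j$, for some $\tau\in T_j$, multiplied on the right by elements $\beta(u)$. This proves the first assertion. The second formula also gives
\[
o_j^*\,(u_1\otimes\dots\otimes u_j)\,o_j=\beta(u_j)\cdots\beta(u_1).
\]
Now \eqref{detour} and (C5) show that
\[
o_j^*\,\theta(\tau)\,o_j=o_{j'}^*\,\theta'(\tau)\,o_{j'}\qquad\text{for all }\tau\in T_c.
\]
For $c_1$ this says that $\beta(u')\beta(u)=\beta(u)\beta(u')$. For $c_2$ it says that $\beta(u)^q=\beta(u)$.
\end{proof}

\begin{proposition}\label{locfin}
The algebra $\C_+$ is locally finite.
\end{proposition}

\begin{proof}
A finite subset of $\C e\C$ consists of sums of finitely many products $y_iz_i$, with $y_i\in\C e$ and $z_i\in e\C$. By Lemma \ref{corner}, the element $e$ and the products $z_iy_l$ generate a finite algebra $B$. Then $\sum_{i,l}y_iBz_l$ is a finite subring containing the subset. So $\C e\C$ is locally finite.

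It remains to show that $\C_+$ is nilpotent modulo $\C e\C$. A path that avoids $0$ can visit a vertex $c$ only at its start, and a vertex $c^*$ only at its end. So if it has length $2q+1$, it contains a path of length $2q-1$ within $\{1,\dots,q\}$. For $j\ge2$, relations (C1) and (C2) give
\[
b_j\,(u_1\otimes\dots\otimes u_j)\,a_j=(u_2\otimes\dots\otimes u_j)\,a_{j-1}b_{j-1}\,(u_1\otimes1\otimes\dots\otimes1).
\]
This replaces a step up followed by a step down with a step down followed by a step up. It preserves the length and lowers the sum of the vertices visited. Repeating it, we reach a path that visits $0$, or one that first descends and then ascends within $\{1,\dots,q\}$. The latter would have length at most $2q-2$. Therefore $\C_+^{2q+1}\subseteq\C e\C$.
\end{proof}

\subsection{Modules}

Let $\ell_0,\dots,\ell_{q+1}$ be distinct integers, larger than the degrees of the $g_i$, and let $\ell$ be their sum. Choose an irreducible polynomial $h_i$ of degree $\ell_i$. The algebra
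\[
V=\prod_{i=0}^{q+1}k[t]/(h_i)
\]
is a quotient of $L$ of dimension $\ell$. Let $\varphi:V\to k$ be its trace map, so that the form $\varphi(yy')$ is non-degenerate.

Put $Y_j=V^{\otimes j}$ for $0\le j\le q$. Let $Y_c$ be the image of $S_c$ in $Y_j\times Y_{j'}$, and let $Y_{c^*}$ be its dual space. Give $Y=\bigoplus_xY_x$ the non-degenerate symmetric form that is the orthogonal sum of the natural pairings on the spaces $Y_c\oplus Y_{c^*}$ and the forms
\[
\langle y_1\otimes\dots\otimes y_j,\ y'_1\otimes\dots\otimes y'_j\rangle=\prod_{i=1}^j\varphi(y_i\,y'_{j+1-i}).
\]
Let $S_j$ and $S_c$ act by multiplication, and let $S_{c^*}$ act by the transposed maps. Define $a_jy=y\otimes1$ and $o_c1=1$, and let $\mu_c,\mu'_c$ be the two projections. Let each $\alpha^*$ act as the adjoint of $\alpha$. This makes $Y$ a $\Pa$-module on which $*$ is the adjoint.

\begin{proposition}\label{module}
The ideal $J$ acts as zero on $Y$, and $\C_+$ maps onto $\End_k(Y)$. Moreover $\dim Y=P(\ell)$, where
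\[
P(\ell)=\sum_{j=0}^q\ell^j+2\ell^2+2\binom{\ell+q-1}{q}.
\]
\end{proposition}

\begin{proof}
We have $b_j(y_1\otimes y)=\varphi(y_1)y$, so $o_j^*$ acts as $\varphi^{\otimes j}$. Relations (C1)--(C4) are now clear. It suffices to check (C5) on the image of $T_c$. There it says that $\varphi(u)\varphi(u')=\varphi(u')\varphi(u)$, or that $\varphi(u)^q=\varphi(u)$, and both hold in $k$.

Next we show that $\mu_c$ is injective, and find its image. The space $Y_{c_1}$ is the graph of the exchange of factors on $V\otimes V$, so it has dimension $\ell^2$. For $c_2$, fix a basis $(v_i)$ of $V$. The linear map $V^{\otimes q}\to V$ that sends $v_i^{\otimes q}$ to $v_i$, and the other basis tensors to $0$, sends every $y^{\otimes q}$ to $y$. So $\mu_{c_2}$ is injective.

Its image is the subalgebra of $V^{\otimes q}$ spanned by the $u^{\otimes q}$. Since $V\cong k[t]/(h_0\cdots h_{q+1})$, we may regard $V^{\otimes q}$ as a quotient of $k[t_1,\dots,t_q]$. The subalgebra contains $1$ and the elements $\prod_i(t_i-a)$ for all $a\in k$. By interpolation it contains all the elementary symmetric functions. It is therefore the space of all symmetric tensors, which has dimension $\binom{\ell+q-1}{q}$. This gives $\dim Y$.

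Finally, $Y_j=S_jo_jY_0$ and $Y_c=S_co_cY_0$. Also $Y_{c^*}=\mu_c^*Y_j$, because $\mu_c$ is injective. Thus $Y=\C z$, where $z=1\in Y_0$. For $a,a'\in\C$, the element $aea'^*$ acts as $y\mapsto az\,\langle a'z,y\rangle$, and these operators span $\End_k(Y)$. The image of $\C_+$ is then a non-zero ideal of $\End_k(Y)$, so it is everything.
\end{proof}

\section{The ring: proof of Theorem \ref{rings}}

Extend scalars from $k$ to $\K$ in $S,D,\Pa,J,\C$ and $Y$, keeping the same names. The involutions and the form are extended using the involution of $\K$. Lemma \ref{vertex} and Propositions \ref{locfin} and \ref{module} remain valid. Let $S^\circ$ be the $\K$-span of the idempotents of $S$. It is a finite subalgebra, since $S$ is commutative and Noetherian.

Write $m_{ij}$ for the $5\times5$ matrix units, and give $\Mat_5(\Pa)$ the involution $(y\,m_{ij})^*=y^*m_{6-j,6-i}$. Let $T=\Theta\times\Theta$, where $(\sigma,\tau)$ acts by conjugation with
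\begin{equation}\label{diag}
\operatorname{diag}\big(\sigma,\ \tau,\ 1,\ (\tau^*)^{-1},\ (\sigma^*)^{-1}\big).
\end{equation}
The involution inverts this matrix, so the action commutes with $*$. Put
\[
M=\bigoplus_{i=1}^5S^\circ m_{ii}\ \oplus\ \bigoplus_{i=1}^4S\,m_{i,i+1}\ \oplus\ D\,m_{51}.
\]
This is invariant under $T$ and $*$, and the subring it generates is
\[
\A'=\bigoplus_iS^\circ m_{ii}\ \oplus\ \bigoplus_{i<j}S\,m_{ij}\ \oplus\ \Mat_5(\Pa_+).
\]
We define $\A=\A'/\Mat_5(J)$. The ideal $\Mat_5(\C_+)$ of $\A$ is locally finite by Proposition \ref{locfin}. The quotient by it consists of upper triangular matrices with diagonal entries in $S^\circ$, so it is nilpotent-by-finite. Hence $\A$ is locally finite.

\begin{lemma}\label{Mtame}
The $\Z T$-module $M$ is tame.
\end{lemma}

\begin{proof}
Let $\Delta=\prod_x\Delta(S_x)$, a set of characters of $\Theta$. By Lemma \ref{vertex}, $\Delta\cap-\Delta=\{0\}$. We consider the summands $N$ of $M$ in turn. The diagonal summands are finite and $T$ acts trivially on them.

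On $Sm_{12}$, the element $(\sigma,\tau)$ acts as multiplication by $\sigma\tau^{-1}$. So $\Delta(N)$ consists of characters $(\psi,-\psi)$ with $\psi\in\Delta$. On $Sm_{23}$ it acts as $\tau$, which gives characters $(0,\psi)$ with $\psi\in\Delta$. The involution maps these two modules isomorphically onto $Sm_{45}$ and $Sm_{34}$.

For an arrow $\alpha:x\to y$, the summand $S_y\alpha S_x\,m_{51}$ is isomorphic to $S_{y^*}\otimes_\K S_x$, with $(\sigma,\tau)$ acting as $\sigma^{-1}$ on each factor. By \eqref{noloop}, the groups $T_{y^*}$ and $T_x$ are different direct factors of $\Theta$. So this summand is finitely generated, and it gives characters $(-\psi,0)$ with $\psi\in\Delta$.

No two non-zero characters of these three kinds are opposite.
\end{proof}

\begin{lemma}\label{Atame}
The ring $\A$ is a tame $T$-ring, with the image of $M$ as generating module.
\end{lemma}

\begin{proof}
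The ring $\Z T$ is Noetherian. By Lemmas \ref{square} and \ref{Mtame}, the kernel of the multiplication map $M\oplus(M\otimes_\Z M)\to\A'$ is therefore a finitely generated module. Let $\A''$ be the quotient of $\F(M)$ by these relations. We claim that the surjection $\A''\to\A'$ is an isomorphism.

In $\A''$ the $m_{ii}$ are orthogonal idempotents with sum $1$, and a diagonal factor in a product can be absorbed by its neighbour. So $\A''$ is the sum of its diagonal part and of the products of consecutive members of the cyclic list
\[
Sm_{12},\quad Sm_{23},\quad Sm_{34},\quad Sm_{45},\quad Dm_{51}.
\]
The relations allow an element of $S$ to be moved from any factor to the next. Hence the products with a given first member and length span a quotient of the corresponding tensor product over $S$ of copies of $S$ and $D$. These tensor products map isomorphically onto independent summands of $\A'$. This proves the claim.

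It remains to show that $\Mat_5(J)$ is generated as an ideal of $\A'$ by finitely many $T$-orbits. It is generated by the sets $S\rho S\,m_{51}$, where $\rho$ runs over a finite generating set of $J$. The map $s\otimes s'\mapsto s^*\rho s'\,m_{51}$ exhibits each of these as a quotient of $S\otimes_\Z S$, with $(\sigma,\tau)$ acting as $\sigma^{-1}$ on both factors. Since $S$ is a tame $\Z\Theta$-module, this module is finitely generated, by Lemma \ref{square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rings}]
By Lemma \ref{Atame} it remains to supply $\pi$, $\epsilon$ and the modules $E$. Let $\varepsilon\in S^\circ$ be the idempotent whose component in $S_j$ is $p_j\otimes p_0^{\otimes(j-1)}$ for $1\le j\le q$, and whose other components are zero. Put
\[
\pi=e\,m_{33},\qquad\epsilon=\varepsilon\,m_{33}.
\]
These are $T$-fixed idempotents of $M$, and $\pi^*=\pi$.

For $Y$ as in \S6.3, let $E=Y^5$, with the form $\sum_i\langle y_i,y'_{6-i}\rangle$. Then $\A$ acts on $E$ with $*$ as the adjoint, and $T$ acts compatibly through the isometries \eqref{diag}. By Proposition \ref{module}, $\Mat_5(\C_+)$ maps onto $\End_\K(E)$. The space $\pi E$ is a copy of $Y_0$, and so is spanned by a vector of norm $1$. Also
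\begin{equation}\label{count}
5\dim E+\dim\epsilon E=25P(\ell)+\sum_{j=1}^q\ell_j\,\ell_0^{\,j-1}.
\end{equation}

We show that \eqref{count} takes every sufficiently large value. For a large integer $b$, take
\[
\ell=(q+2)^2b,\qquad\ell_0=b,\qquad jb<\ell_j\le(j+1)b\quad(1\le j\le q).
\]
Then $\ell_{q+1}=\ell-\ell_0-\dots-\ell_q$ exceeds $(q+1)b$, so the $\ell_i$ are large and distinct, as required. Each $\ell_j$ with $1\le j\le q$ ranges over $b$ consecutive values, and so serves as a digit in base $b$. Hence \eqref{count} runs through the $b^q$ consecutive integers starting at
\[
F(b)=25P\big((q+2)^2b\big)+\sum_{j=1}^q(jb+1)\,b^{j-1}.
\]
Since $F$ is a polynomial of degree $q$ with positive leading coefficient, we have $0<F(b+1)-F(b)\le b^q$ for all large $b$. These intervals therefore cover all sufficiently large integers. This proves Theorem \ref{rings}, and completes the proof of the main theorem.
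\end{proof}

\end{document}
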